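\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{sit}[Theorem]{}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Proj}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}

\begin{document}

\title[Towers of curves as hyperbolic hypersurfaces]
{Towers of curves as hyperbolic hypersurfaces\\
of polynomial degree in $\Proj^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{32Q45, 14J70, 14G05, 11G35}
\keywords{Projective hypersurface, irrational pencil, Kobayashi
hyperbolic, rational points, symmetric product}

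\begin{abstract}
We construct normal hypersurfaces of degree $O(n^{3.17})$ in
$\Proj^n$, defined over $\Q$, in which every subvariety of positive
dimension dominates a curve of genus at least $2$. They are
Kobayashi hyperbolic and have finitely many points over every
number field. A variant of degree $O(n^7)$ over $\F_p(t)$ has
finitely many points over every finitely generated extension. The
earlier constructions of this kind have degree exponential in $n$.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $X$ be a projective algebraic set over an algebraically closed
field $k$. We call an irreducible curve over $k$ {\it admissible}
if its geometric genus is at least $2$ and, in characteristic
$p>0$, it is not birational to a curve defined over
$\overline{\F}_p$. We say that $X$ is {\it totally fibered} if
every irreducible subvariety of $X$ of positive dimension has a
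dominant rational map to an admissible curve. For $X$ defined over
a field $K_0$, we require this over every algebraically closed
extension of $K_0$.

This is a strong form of hyperbolicity, under which questions about
$X$ become questions about curves. Over $\C$, a totally fibered $X$
contains no entire curve, and so it is Kobayashi hyperbolic
\cite{br}. Over a finitely generated field $K_0$ it is {\it
Mordellic}, that is $X(K)$ is finite for every finitely generated
extension $K$ of $K_0$. In characteristic $0$, Lang \cite{la}
conjectured that the last two properties are equivalent.

A hypersurface of degree $\le 2n-3$ in $\Proj^n$ contains a line.
One would like to know how close to this bound one can come with
hypersurfaces whose hyperbolicity has such a geometric reason. We
prove the following theorem.

\begin{Theorem}\label{mainthm} Let $n\ge 2$.

\noindent $(i)$ There is a normal, geometrically integral, totally
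fibered hypersurface $X\subseteq\Proj^n$ over $\Q$ with
$$\deg X<4\,(4n)^{\log_2 9}<4\,(4n)^{3.17}\,.$$
In particular, $X$ is Kobayashi hyperbolic and Mordellic.

\noindent $(ii)$ For every prime $p$ there is a geometrically
integral, totally fibered hypersurface $X\subseteq\Proj^n$ over
$\F_p(t)$ with $\deg X<5\,(4n)^7$. In particular, $X$ is Mordellic.
\end{Theorem}

On the way to $(i)$ we write down a pencil of hypersurfaces of
degree $<(4n)^{3.17}$, with explicit integer coefficients, {\it
all} of whose members are totally fibered.

The geometric constructions known to us lead to exponential
degrees. Shiffman and Zaidenberg \cite{sz1}, and Ciliberto and
Zaidenberg \cite{cz}, obtained hyperbolic hypersurfaces in
$\Proj^3$ and $\Proj^4$ by projecting symmetric products of curves.
There a curve of degree $\delta$ gives an $r$-fold of degree
$\delta^r$. Closest to the present paper are the constructions of
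Shirosaki \cite{sh} and Fujimoto \cite{fu}, of degrees $13^n$ and
$2^n$ respectively, which adjoin one variable at a time by
substituting polynomials into each other. Noguchi \cite{no} proved
that Shirosaki's hypersurfaces have finitely many points over every
number field. We borrow from these papers the idea of iterated
substitution, and that of using it for rational points.

For hyperbolicity alone, analytic methods give lower degrees than
ours. Value distribution theory provides examples of degree
$4(n-1)^2$ \cite{sz2}, and Guo, Hou and Xie \cite{ghx} have shown
that for large $n$ almost every hypersurface of degree $\ge 2n-2$
is hyperbolic. These methods do not produce fibrations, and do not
bound rational points. In December 2026 Alp\"oge announced a proof
of the conjectures of Vojta and Bombieri--Lang (see
\cite[footnote 1]{ghx}). Combined with \cite{sz2, ghx} and
\cite{qt}, it would give smooth Mordellic hypersurfaces over $\Q$
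of lower degree, and so supersede the last assertion of $(i)$. We
make no use of it. Those conjectures do not provide totally fibered
hypersurfaces, and they do not concern the positive characteristic
setting of $(ii)$.

Our starting point is simple. All level curves of $x^3+y^4+y$ have
genus $\ge 2$. Substituting this polynomial into itself along a
balanced binary tree, rather than along a chain, one gets a
polynomial of degree $4^h$ in $2^h$ variables whose level sets are
towers of such curves. However, their projective closures contain a
large linear space at infinity. The main point is to find a
substitution which loses no information when an intermediate value
becomes infinite or indeterminate. We call it a {\it splitting
pencil}.

In \S\ref{s1} we reduce the theorem, for all $n$ at once, to the
existence of one splitting pencil of surfaces in $\Proj^3$. In
\S\ref{s2} we exhibit such a pencil of degree $9$ over $\Q$, which
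gives $(i)$. In \S\ref{s3} we find one over $\F_p(t)$, which gives
$(ii)$; here isotrivial curves must be avoided. In \S\ref{s4} we
apply the method to the symmetric products of a hypersurface.

The theorem falls short of the optimal picture in two respects. The
degree is polynomial but not linear, and we do not know the best
exponent. Besides, for $n\ge 3$ our hypersurfaces are singular. For
totally fibered hypersurfaces this cannot be avoided, see Remark
\ref{singular}.

\section{First part of the proof: reduction to a pencil of
surfaces}\label{s1}

\begin{sit}\label{conv}
Throughout, $K_0$ is either $\Q$ or $\F_p(t)$, and $k$ is an
arbitrary algebraically closed field containing $K_0$. We call an
extension $L$ of $k$ {\it inert} if every $L$-point of an
admissible curve over $k$ is a $k$-point. Thus the function field
of an irreducible variety $Z$ over $k$ is inert if and only if $Z$
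dominates no admissible curve. For instance, $k(\Proj^n)$ is inert.

A pair $(a,b)\in L^2$ is called {\it dependent} if $a$ and $b$ are
linearly dependent over $k$. This includes the cases $a=0$ and
$b=0$. If a non-zero binary form over $k$ vanishes at $(a,b)$ then
$(a,b)$ is dependent, since the form is a product of linear
factors.
\end{sit}

\begin{Lemma}\label{criterion}
Let $X$ be a projective algebraic set over $K_0$.

\noindent $(i)$ If $X(L)=X(k)$ for every $k$ and every inert
extension $L$ of $k$, then $X$ is totally fibered.

\noindent $(ii)$ If $X$ is totally fibered then it is Mordellic,
and for $K_0=\Q$ it is Kobayashi hyperbolic.
\end{Lemma}

\begin{proof}
$(i)$ If an irreducible subvariety $Z\subseteq X_k$ dominates no
admissible curve, then its generic point lies in $X(k(Z))=X(k)$.
Hence $Z$ is a point.

$(ii)$ Suppose that $X(K)$ is infinite for a finitely generated
extension $K$ of $K_0$. The Zariski closure of $X(K)$ in
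$X_{\overline K}$ has a component $Z$ of positive dimension, and
$Z\cap X(K)$ is dense in $Z$. Take a dominant map
$Z\dashrightarrow C$ to a smooth, projective, admissible curve. All
these data are defined over a finite extension $K'$ of $K$, and
then $C(K')$ is infinite. But an admissible curve has finitely many
points over any finitely generated field. This is the theorem of
Faltings \cite{fa} in characteristic $0$, and of Grauert and Samuel
\cite{sa} in characteristic $p$.

Similarly, the Zariski closure of a non-constant entire curve in
$X(\C)$ would dominate a smooth projective curve $C$ of genus
$\ge 2$. This would give a non-constant holomorphic map $\C\to C$,
which is impossible. We conclude by Brody's theorem \cite{br}.
\end{proof}

\begin{sit}\label{splitting}
A {\it splitting pencil} of degree $m$ over $K_0$ is a pair of
forms $P,Q\in K_0[x,s,y,z]$ of degree $m$ with the following
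property. For every $k$, every inert extension $L$ of $k$ and every
$(x,s,y,z)\in L^4$,
$$(P,Q)(x,s,y,z)\ \text{is dependent}\quad\Longrightarrow\quad
(x,s)\ \text{and}\ (y,z)\ \text{are dependent}.$$
Given such a pencil, we define pairs of forms $(P_h,Q_h)$ of degree
$m^h$ in $2^h$ pairs of variables $v_1,\ldots,v_{2^h}$. We let
$(P_0,Q_0):=v_1$ and
$$(P_{h+1},Q_{h+1}):=(P,Q)\bigl(P_h(v'),\,Q_h(v'),\,
P_h(v''),\,Q_h(v'')\bigr)\,,$$
where $v'$ stands for the first $2^h$ pairs and $v''$ for the last
$2^h$ pairs. By induction on $h$, if $L$ is inert and $(P_h,Q_h)$
is dependent at a point of $(L^2)^{2^h}$, then so are all the pairs
$v_j$ at this point.
\end{sit}

\begin{sit}\label{leaves}
Next we substitute linear forms on $\Proj^n$ for the variables. We
let $\theta=2$ if $K_0=\Q$ and $\theta=t$ if $K_0=\F_p(t)$. To a
vector $a=(a_0,\ldots,a_n)$ we attach the polynomial
$g_a(T)=\sum a_iT^i$ and the pairs
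$$v_j(a):=\bigl(g_a(\theta^j),\,g_a(\theta^{j+1})\bigr),
\qquad j\ge 1\,.$$
The following lemma is the usual argument with the folded
Wronskian, cf.\ \cite{gk}.
\end{sit}

\begin{Lemma}\label{wronskian}
Let $L$ be any extension of $k$, and let $a\in L^{n+1}$. If
$v_j(a)$ is dependent for $j=1,\ldots,2n-1$ then $a$ is a multiple
of a vector in $k^{n+1}$.
\end{Lemma}

\begin{proof}
Choose non-trivial relations
$\alpha_jg_a(\theta^j)+\beta_jg_a(\theta^{j+1})=0$ with
$\alpha_j,\beta_j\in k$. Regarded as linear equations in $a$, they
define a subspace $E\subseteq k^{n+1}$ with $a\in E\otimes_kL$. We
must show that $\dim E\le 1$.

For non-zero $b,c\in E$, the polynomial
$$g_b(T)g_c(\theta T)-g_b(\theta T)g_c(T)$$
has degree $\le 2n-1$, and it vanishes at the $2n$ distinct points
$0,\theta,\ldots,\theta^{2n-1}$. Hence it is zero, and $g_b/g_c$ is
invariant under $T\mapsto\theta T$. As $\theta$ is not a root of
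unity, $g_b/g_c$ is constant.
\end{proof}

\begin{Proposition}\label{pencil}
Suppose that there is a splitting pencil of degree $m$ over $K_0$.
Then for every $n\ge 2$ there are linearly independent forms $F,G$
on $\Proj^n$ over $K_0$, of the same degree $<(4n)^{\log_2m}$, such
that
\begin{itemize}
\item[$(*)$] for every inert extension $L$ of $k$, any point of
$\Proj^n(L)$ at which $(F,G)$ is dependent lies in $\Proj^n(k)$.
\end{itemize}
In particular, all the hypersurfaces $\alpha F+\beta G=0$ are
totally fibered.
\end{Proposition}

\begin{proof}
Let $h$ be the least integer with $2^h\ge 2n-1$, so that $2^h<4n$.
We let
$$(F,G)(a):=(P_h,Q_h)\bigl(v_1(a),\ldots,v_{2^h}(a)\bigr)\,.$$
These forms have degree $m^h<(4n)^{\log_2m}$, and $(*)$ follows
from \ref{splitting} and Lemma \ref{wronskian}. Applying $(*)$ to
the generic point of $\Proj^n$, we see that $F$ and $G$ are
linearly independent. The last assertion follows as in Lemma
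\ref{criterion}$(i)$.
\end{proof}

\begin{sit}\label{root}
To pass to an integral hypersurface we use one more curve. Let
$\ell\ge 4$ be an integer which is non-zero in $K_0$, and let
$\lambda_1,\ldots,\lambda_\ell\in K_0$ be distinct. The plane curve
$$\Gamma_\lambda:\qquad
\tau^\ell=\prod_{i=1}^\ell(\xi-\lambda_i\eta)$$
is smooth, of genus $\ge 3$. In characteristic $p$ we also require
that the cross ratio of $\lambda_1,\ldots,\lambda_4$ be
transcendental over $\F_p$. Then $\Gamma_\lambda$ is admissible.
Indeed, if it had a model over $\overline\F_p$, all its
automorphisms would be defined over $\overline\F_p$. The same would
hold for the quotient map $(\xi:\eta)$, up to a change of
coordinate, and for its branch points $\lambda_i$.

Notice that the $\lambda_i$ can be chosen outside any given finite
set.
\end{sit}

\begin{Proposition}\label{reduction}
Suppose that there is a splitting pencil of degree $m$ over $K_0$,
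and let $\ell$ be as in \ref{root}. Then for every $n\ge 2$ there
is a geometrically integral hypersurface $X\subseteq\Proj^n$ over
$K_0$, of degree $<\ell\,(4n)^{\log_2m}$, such that $X(L)=X(k)$ for
every $k$ and every inert extension $L$ of $k$. If $K_0=\Q$ then
$X$ can be taken normal.
\end{Proposition}

\begin{proof}
We take $F,G$ as in Proposition \ref{pencil} and divide them by
their greatest common divisor. Property $(*)$ persists. So we may
assume that $F$ and $G$ are coprime, of degree $d$ with
$1\le d<(4n)^{\log_2m}$.

In characteristic $0$, the divisor $F=\lambda G$ is reduced for all
but finitely many $\lambda$. Indeed, $d(F/G)$ vanishes along any
multiple component, and two members of the pencil have no component
in common. In characteristic $p$ we write $F/G=\psi^{p^r}$ over
$\overline{K}_0$, with $d\psi\neq 0$. The same argument shows that,
for all but finitely many $\lambda$, every component has
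multiplicity $p^r$. We choose the $\lambda_i$ in \ref{root} outside
the exceptional values, and we let
$\Phi:=\prod_i(F-\lambda_iG)$.

Consider the cyclic cover $Y=\{\tau^\ell=\Phi\}$ of $\Proj^n$, in
the total space of $\cO(d)$. It is geometrically integral, because
the multiplicities in $\Phi$ are prime to $\ell$. In characteristic
$0$ the form $\Phi$ is reduced. Then $Y$ is a hypersurface in a
smooth variety and is smooth in codimension $1$, whence normal.

The linear system spanned by $\tau$ and the forms of degree $d$
embeds $Y$ into the cone over a Veronese variety. As $\dim Y\ge 2$,
its general member $\{\tau=W\}$ is geometrically integral
\cite[Thm.~6.3]{jo}, and it is normal in characteristic $0$
\cite{se}. Since $K_0$ is infinite, we can choose the form $W$ over
$K_0$. This member projects isomorphically onto the hypersurface
$$X:\qquad W^\ell=\prod_{i=1}^\ell(F-\lambda_iG)$$
of degree $\ell d$.

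Let $L$ be inert. At a point of $X(L)$, the vector $(W,F,G)$ either
is zero or defines an $L$-point of $\Gamma_\lambda$, which must be
a $k$-point. In both cases $(F,G)$ is dependent. By $(*)$ our point
lies in $X(k)$.
\end{proof}

\section{Second part of the proof: a splitting pencil of degree
$9$}\label{s2}

In this section $K_0=\Q$. In view of Lemma \ref{criterion} and of
Proposition \ref{reduction} with $\ell=4$, part $(i)$ of Theorem
\ref{mainthm} is a consequence of the following result.

\begin{Proposition}\label{nine}
Let $u:=y^4+s^3y+sx^3$. Then the forms
\begin{equation}\label{PQ}
P:=zu^2+2s^5u+s^4z^5,\qquad Q:=su^2+2z^5u-s^5z^4
\end{equation}
give a splitting pencil of degree $9$ over $\Q$.
\end{Proposition}

Off the plane $s=0$, each surface $\alpha P+\beta Q=0$ is fibered
in level curves of $u$ over a hyperelliptic curve. We have to bound
the genus of all these curves, including the degenerate ones. This
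is done in the next two lemmas.

\begin{Lemma}\label{inner}
For every $w\in k$, the affine curve $E_w:\ x^3+y^4+y=w$ is
irreducible, of geometric genus $\ge 2$.
\end{Lemma}

\begin{proof}
Let $f:=y^4+y-w$. Since $4f-yf'=3y-4w$, the polynomial $f$ has at
most one multiple root, and such a root is double. So
$x^3=-f(y)$ is an irreducible cyclic triple cover of the line,
totally ramified at infinity and at $3$ or $4$ further points. Its
genus is $2$ or $3$.
\end{proof}

\begin{Lemma}\label{outer}
For every $(\alpha:\beta)\in\Proj^1(k)$, the affine curve
$$D_{\alpha,\beta}:\qquad
(\alpha z+\beta)\,w^2+2(\alpha+\beta z^5)\,w
+z^4(\alpha z-\beta)=0$$
in the $(z,w)$-plane is irreducible, of geometric genus $\ge 2$.
\end{Lemma}

\begin{proof}
The three coefficients of this quadratic equation in $w$ have no
common root. Indeed, a common root of the first and the last one
forces $\beta=z=0$, and then the middle one equals $2\alpha\neq 0$.
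The discriminant is $4\Delta$, where
$$\Delta=\beta^2z^{10}-\alpha^2z^6+2\alpha\beta z^5+\beta^2z^4
+\alpha^2\,.$$
It suffices to show that $\Delta$ has at least $6$ simple roots,
for then $D_{\alpha,\beta}$ is an irreducible double cover of the
$z$-line with at least $6$ branch points.

We extend the $5$-adic valuation of $\Q$ to $k$, and we scale
$(\alpha,\beta)$ so that both entries are integral and one of them
is a unit. We denote reduction by a bar. Since $k$ is algebraically
closed, every simple root of $\bar\Delta$ lifts to a simple root of
$\Delta$. There are three cases.

If $\bar\beta=0$ then $\bar\Delta=\bar\alpha^2(1-z^6)$. If
$\bar\alpha=0$ then $\bar\Delta=\bar\beta^2z^4(z^6+1)$. Both
polynomials have $6$ simple roots in characteristic $5$.

If $\bar\alpha\bar\beta\neq 0$ then $\deg\bar\Delta=10$,
$\bar\Delta(0)\neq 0$ and
$$\bar\Delta'=-z^3(\bar\alpha^2z^2+\bar\beta^2)\,.$$
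Apart from $0$, this derivative has two roots, both simple. Hence
$\bar\Delta$ has at most two multiple roots, and they are double.
At least $6$ simple roots remain.
\end{proof}

\noindent {\it Proof of Proposition \ref{nine}.}
Let $L$ be inert, and suppose that $\alpha P+\beta Q$ vanishes at
$(x,s,y,z)\in L^4$, where $(\alpha:\beta)\in\Proj^1(k)$.

If $s=0$ then $(x,s)$ is dependent. Moreover $u=y^4$, and our
equation reads
$$zy^4(\alpha y^4+2\beta z^4)=0\,.$$
The left hand side is a non-zero binary form over $k$, so $(y,z)$
is dependent too.

If $s\neq 0$ we may assume by homogeneity that $s=1$. Then $(z,u)$
is an $L$-point of $D_{\alpha,\beta}$, and $z,u\in k$ by Lemma
\ref{outer}. Thus $E_u$ is a curve over $k$, and $(x,y)$ is an
$L$-point of it. By Lemma \ref{inner} we get $x,y\in k$. Again both
pairs are dependent. \qed
\medskip

This proves Theorem \ref{mainthm}$(i)$. Formulas (\ref{PQ}),
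\ref{splitting} and \ref{leaves} give the explicit pencil mentioned
in the Introduction. It can be transplanted to any variety.

\begin{Corollary}
Every irreducible projective variety $V\subseteq\Proj^N$ of
dimension $n\ge 2$, over a field of characteristic $0$, has a
totally fibered section by a hypersurface of degree
$<(4n)^{3.17}$.
\end{Corollary}

\begin{proof}
Pull back a member of the pencil of Proposition \ref{pencil} by a
finite linear projection $V\to\Proj^n$. A finite morphism preserves
the dimensions of subvarieties, so the preimage is totally fibered.
\end{proof}

\begin{remark}\label{singular}
Let $X\subseteq\Proj^n$, $n\ge 3$, be a complex hypersurface which
is smooth in codimension $2$. Its section by a general $\Proj^3$ is
a smooth surface without holomorphic $1$-forms. Hence every
rational map from $X$ to a curve of positive genus is constant, and
$X$ is not totally fibered. So the singular locus of the normal
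hypersurfaces of Theorem \ref{mainthm}$(i)$ has the least possible
dimension, namely $n-3$.
\end{remark}

\section{Third part of the proof: positive characteristic}
\label{s3}

In characteristic $p$ a bound on the genus is not enough, since the
Frobenius map gives infinitely many points on an isotrivial curve.
We use here another splitting pencil, of higher degree, which
involves only one fixed curve and one pencil of plane curves.

\begin{sit}\label{general}
Let $\Gamma_\lambda$ be an admissible curve of degree $\ell$ as in
\ref{root}. Let $A,B\in K_0[\xi,\eta,\zeta]$ be forms of degree
$\mu$ such that
\begin{itemize}
\item[$(a)$] for every $k$ and every
$(\alpha:\beta)\in\Proj^1(k)$, the plane curve $\alpha A+\beta B=0$
is irreducible and admissible;
\item[$(b)$] $A$ and $B$ have no common zero on the line $\xi=0$.
\end{itemize}
We let $u:=\prod_{i=1}^\ell(x-\lambda_iy)$ and
\begin{align*}
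A_1&:=A(u,z^\ell,s^\ell), & B_1&:=B(u,z^\ell,s^\ell),\\
P&:=A(A_1,B_1,y^{\ell\mu}), & Q&:=B(A_1,B_1,y^{\ell\mu}).
\end{align*}
\end{sit}

\begin{Lemma}\label{generalsplit}
$(P,Q)$ is a splitting pencil of degree $\ell\mu^2$.
\end{Lemma}

\begin{proof}
Let $L$ be inert. By $(a)$, a vector in $L^3$ at which $(A,B)$ is
dependent is a multiple of a vector in $k^3$. Suppose that $(P,Q)$
is dependent at $(x,s,y,z)\in L^4$. Then $(A_1,B_1,y^{\ell\mu})$ is
a multiple of a vector in $k^3$. In particular $(A_1,B_1)$ is
dependent, and so $(u,z^\ell,s^\ell)$ is also a multiple of a
vector in $k^3$.

If $s=z=0$ there is nothing to prove. Otherwise, after scaling, one
of $s,z$ equals $1$, and then $s,z,u\in k$. It remains to show that
$x,y\in k$.

If $u\neq 0$ then $(x,y)$ lies on the affine curve
$\prod(x-\lambda_iy)=u$, which is birational to $\Gamma_\lambda$
over $k$. Hence $x,y\in k$.

If $u=0$ then, by $(b)$, $(A_1,B_1)$ is a non-zero vector in $k^2$.
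It follows that $y^{\ell\mu}\in k$, whence $y\in k$. Finally,
$x=\lambda_iy\in k$ for some $i$.
\end{proof}

\begin{sit}\label{lefschetz}
We say that a pencil of plane curves of degree $\mu\ge 4$ is {\it
nodal} if each member is smooth or has a single singular point,
which is an ordinary node. All members are then irreducible, of
geometric genus $\ge\binom{\mu-1}{2}-1$.

In any characteristic, a general pencil is nodal. Indeed, forms of
degree $\mu$ realize any $2$-jet at a point, and any two $1$-jets
at distinct points. So the curves with two singular points, or with
a singular point other than a node, form a set of codimension
$\ge 2$, and a general line misses it.
\end{sit}

\begin{Lemma}\label{quintics}
There are quintic forms $A,B$ over $\F_p(t)$ satisfying conditions
$(a)$ and $(b)$ of \ref{general}.
\end{Lemma}

\begin{proof}
Choose a nodal pencil of quartics $(A_0,B_0)$ over a finite field
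$\kappa_0$ of characteristic $p$, and an irreducible polynomial
$\pi\in\F_p[t]$ with $\F_p[t]/(\pi)\simeq\kappa_0$. The pairs of
quintics with coefficients in $\F_p[t]$ such that
$$A\equiv\xi A_0,\qquad B\equiv\xi B_0\pmod\pi$$
are Zariski dense among all pairs of quintics, since each
coefficient runs over an infinite set. So we can choose such a pair
which spans a nodal pencil and satisfies $(b)$.

Every member $\Gamma=\{\alpha A+\beta B=0\}$ is irreducible, of
geometric genus $\ge 5$. Suppose that $\Gamma$ is birational over
$k$ to a smooth projective curve $C$ defined over a finite field.
Let $K\subseteq k$ be a finitely generated extension of $\F_p(t)$
over which $\alpha$, $\beta$, $C$ and the birational map are
defined. The $\pi$-adic valuation extends to a discrete valuation
of $K$, with ring $R$ and residue field $\kappa$. We scale
$(\alpha,\beta)$ so that $\alpha,\beta\in R$ and one of them is a
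unit.

The equation of $\Gamma$ now defines a scheme over $R$ whose
special fiber is the union of the line $\xi=0$ and the quartic
$\Gamma_0=\{\bar\alpha A_0+\bar\beta B_0=0\}$. This quartic is
geometrically integral, of geometric genus $2$ or $3$. The scheme
is smooth over $R$ at the generic point of $\Gamma_0$, and so we
get a discrete valuation of $K(\Gamma)=K(C)$ with residue field
$\kappa(\Gamma_0)$.

Consider the center of this valuation on the regular
$2$-dimensional scheme $C\times\operatorname{Spec}R$. If it is the
generic point of the special fiber, then $\Gamma_0$ is birational
to $C_\kappa$ and has genus $\ge 5$. If it is a closed point, then
by Abhyankar's theorem \cite[Prop.~3]{ab} the residue field is a
rational function field over a finite extension of $\kappa$, and
$\Gamma_0$ has genus $0$. Both cases are impossible. Hence $\Gamma$
is admissible.
\end{proof}

\noindent {\it Proof of Theorem \ref{mainthm}$(ii)$.}
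We let $\ell=4$ if $p\neq 2$ and $\ell=5$ if $p=2$. Lemmas
\ref{generalsplit} and \ref{quintics} provide a splitting pencil of
degree $25\ell<2^7$ over $\F_p(t)$. It remains to apply Proposition
\ref{reduction} and Lemma \ref{criterion}. \qed

\section{On symmetric products of hypersurfaces}\label{s4}

For a variety $X$, we denote by $X(e)$ its $e$-fold symmetric
product. Cadorel, Campana and Rousseau \cite{ccr} used jet
differentials to prove that $X(e)$ is hyperbolic for a generic
hypersurface of sufficiently large degree. Our method gives
examples, of polynomial degree for fixed $e$, in which this is
inherited from symmetric products of curves.

\begin{Proposition}\label{symmetric}
Let $e\ge 1$, $n\ge 2$ and $\mu:=2e+3$. There is a normal,
geometrically integral hypersurface $X\subseteq\Proj^n$ over $\Q$,
of degree $<\mu\,(4n)^{3\log_2\mu}$, such that $X(e)$ is Kobayashi
hyperbolic and $X$ has only finitely many points of degree $\le e$
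over any number field.
\end{Proposition}

\begin{sit}\label{gonality}
We recall two facts about a smooth projective curve $C$ of gonality
$>2e$ in characteristic $0$. First, for $j\le e$ the Abel--Jacobi
map embeds $C(j)$ in the jacobian, and the image contains no
translate of a non-zero abelian subvariety \cite[Lemma 1]{ah}. By
Bloch's theorem \cite{ka}, $C(j)$ is therefore hyperbolic. Second,
if $C$ is defined over a number field then it has only finitely
many points of degree $\le e$ over that field \cite{fr}.

The normalization of a plane curve of degree $\mu$ with at most one
node, and no other singularity, has gonality $\ge\mu-2>2e$. Indeed,
its canonical system contains all the curves of degree $\mu-4$,
completed by a fixed line through the node, if any. These separate
any $\mu-3$ distinct points off the line. By the Riemann--Roch
theorem, a general fiber of a map to $\Proj^1$ must have more than
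$\mu-3$ points.
\end{sit}

\noindent {\it Proof of Proposition \ref{symmetric}.}
In this proof, `admissible' means `of gonality $>2e$', and the
words `inert', `splitting' and `totally fibered' are modified
accordingly. The proofs of Lemma \ref{criterion}$(i)$, Propositions
\ref{pencil} and \ref{reduction} and Lemma \ref{generalsplit} do
not change, as long as $\Gamma_\lambda$ is admissible in the new
sense.

We take $\ell=\mu$ and a general pencil $(A,B)$ of degree $\mu$
over $\Q$. By \ref{lefschetz} and \ref{gonality}, all the
conditions of \ref{general} hold. We get a splitting pencil of
degree $\mu^3$. Proposition \ref{reduction} then gives a normal,
geometrically integral hypersurface $X$ of the required degree such
that $X(L)=X(k)$ for all inert $L$.

Every subvariety of $X$ of positive dimension dominates a curve of
gonality $>2e$. So the argument of Lemma \ref{criterion}$(ii)$,
applied to the Zariski closure of the set of points of degree
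$\le e$, shows that this set is finite.

Let $\cM$ be the field of meromorphic functions on $\C$. We claim
that any extension $L$ of $\cM$ of degree $j\le e$ is inert over
$\C$. Indeed, let $C$ be a smooth projective admissible curve. The
$j$ conjugates of a point of $C(L)$ form an $\cM$-point of $C(j)$,
that is a holomorphic map $\C\to C(j)$. This map is constant by
\ref{gonality}, so our point lies in $C(\C)$.

Now a holomorphic map $f:\C\to X(e)$ is a Galois stable unordered
$e$-tuple of points of $X$ over the algebraic closure of $\cM$.
Each of these points is defined over an extension of $\cM$ of
degree $\le e$, and hence lies in $X(\C)$. Thus $f$ is constant,
and $X(e)$ is hyperbolic by Brody's theorem. \qed

\end{document}
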